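\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=0.9in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{claim*}{Claim}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bd}{\widehat{\partial}}
\newcommand{\Fat}{\mathcal{F}}
\newcommand{\Jul}{\mathcal{J}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\title{Periodic boundary points for Fatou components of arbitrary transcendental maps}
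\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ be an attracting basin, a parabolic basin or a doubly parabolic Baker domain of a transcendental meromorphic map. We prove that accessible repelling periodic points are dense in $\partial U$. Nothing is assumed about the singular values, the connectivity of $U$, or the recurrence of the boundary map. Thus the theorem of Przytycki and Zdunik for rational maps holds for all transcendental meromorphic maps, and the hypotheses in Jov\'e's extensions of it can be removed. We also show that every non-univalent periodic Fatou component has infinitely many periodic boundary points, and we determine the closure of the repelling ones which have a periodic access. The proofs combine a length--area estimate, a lemma on forbidden words, and potential theory for inner functions.
\end{abstract}

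\section{Introduction}

Periodic points are dense in the Julia set of a rational or transcendental map. A closed invariant subset of the Julia set, however, need not contain any of them. This paper deals with the invariant subsets which bound the regions of stable behaviour.

Let $f\colon\C\to\Chat$ be a meromorphic map, neither constant nor M\"obius. Its {\em Fatou set} $\Fat(f)$ is the largest open set on which the iterates $f^n$ are defined and form a normal family, and its {\em Julia set} is $\Jul(f)=\Chat\sm\Fat(f)$. A periodic component of $\Fat(f)$ is an {\em attracting basin}, a {\em parabolic basin}, a {\em rotation domain} or a {\em Baker domain}; see \cite{Ber93}. Here a basin always means a periodic component of the immediate basin. Baker domains are further divided into {\em doubly parabolic}, {\em hyperbolic} and {\em simply parabolic} ones. The following problem is the subject of \cite{Jov24a}.

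\begin{question*}
For which periodic Fatou components $U$ are the periodic points in $\partial U$ dense in $\partial U$?
\end{question*}

For basins of rational maps the answer has been known for three decades.

\begin{thm*}{\bf (Przytycki--Zdunik, {\normalfont\cite{PZ94}})}
The boundary of an attracting or parabolic basin of a rational map contains a dense set of periodic points.
\end{thm*}

The transcendental versions obtained so far concern simply connected components, and they require control of the singular values. Let $P(f)$ be the closure of the union of their forward orbits. Jov\'e \cite[Thm.~A]{Jov24a} proved density for simply connected basins, and for simply connected doubly parabolic Baker domains with recurrent boundary map, provided that $P(f)$ avoids both a disk centred on $\partial U$ and a crosscut neighbourhood in $U$. See also \cite{JF23} for entire maps. In \cite{Jov24b}, Pesin theory is used to replace the condition on the disk by conditions on the Lyapunov exponent of harmonic measure and on the singular values near $\partial U$; the condition on the crosscut remains. As pointed out in \cite{Jov24a}, without such assumptions even the existence of one periodic boundary point was an open problem.

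We show that none of these assumptions is needed. As in \cite{Jov24a}, we work in the class $\K$ of maps which are meromorphic outside a compact countable subset of $\Chat$. It contains all rational, entire and meromorphic maps together with their iterates.

\begin{thmA}{\bf (Density of periodic boundary points)}
Let $f\in\K$, and let $U$ be an attracting basin, a parabolic basin or a doubly parabolic Baker domain of $f$, of any period and any connectivity. Then the repelling periodic points in $\partial U$ which are accessible from $U$ are dense in $\partial U$.
\end{thmA}

The points we find are accessible in a dynamical way. We say that a periodic point $p\in\partial U$ has a {\em periodic access} if there are $k\geq1$ and a curve $\Gamma\colon[0,\infty)\to U$ such that
\[
\Gamma(t)\to p\ \text{ as } t\to\infty,\qquad f^k(\Gamma(t+1))=\Gamma(t)\ \text{ for all } t\geq0 .
\]
Let $\Per(U)$ be the set of repelling periodic points in $\partial U$ with a periodic access. Our second theorem locates this set for every non-univalent component, whatever its type.

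\begin{thmB}{\bf (Periodic points and backward orbits)}
Let $f\in\K$, and let $U$ be a Fatou component of period $q$ such that $f^q|_U$ is not injective. Then the closure $\Lambda(U)$ of $\Per(U)$ in $\Chat$ is a non-empty perfect set. For Lebesgue almost every $w\in U$, it equals the set of accumulation points of
\[
\{y\in U\colon f^{qn}(y)=w\text{ for some }n\geq0\}.
\]
In particular, $\partial U$ contains infinitely many accessible repelling periodic points.
\end{thmB}

For non-univalent simply connected Baker domains of hyperbolic or simply parabolic type, infinitely many periodic boundary points were found in \cite[Thm.~D]{Jov24c}, again under a hypothesis on $P(f)$.

The restrictions left in the two theorems cannot be dropped. For suitable $\alpha$, the map $z+2\pi i\alpha+e^z$ has a univalent Baker domain all of whose boundary points escape \cite{BW91}, so Theorem~B fails for univalent components. There are also non-univalent Baker domains, not of doubly parabolic type, in whose boundary periodic points are not dense; see \cite[Prop.~C]{Jov24c} and the examples in \cite{BZ12}.

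Let us describe the proofs. For a general transcendental map there may be no disk on which all inverse branches are defined, and we do not look for one. We lift paths instead. We fix a conformal metric of finite area in which the singularities and the critical points of all iterates are infinitely far away. A length--area argument, of the kind used in the star theorem of Gross \cite{Gro18}, shows that a typical path in $U$ can be lifted along every backward orbit in $U$, and that the lengths of all these lifts are square-summable.

Finitely many such paths generate a {\em geometric coding tree}. These trees, and area estimates for their edges, come from the work of Przytycki and his coauthors \cite{Prz86,PS91,PZ94}. Square-summability implies that few edges are long. We declare the corresponding words forbidden, and a lemma of Miller \cite{Mil12} provides a non-empty subshift which avoids them all. Its branches, and all their shifts, converge at a uniform exponential rate, and their limits form a compact expanding set. A periodic point with a periodic access is then obtained by closing up a recurrent branch, as in \cite{PZ94}. This proves Theorem~B.

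To deduce Theorem~A we must show that backward orbits inside $U$ accumulate at every boundary point. For doubly parabolic inner functions the corresponding fact is due to Bargmann \cite[Thm.~2.24]{Bar08}. It does not transfer directly, because a crosscut neighbourhood need not be small in the plane. Nor can we use the recurrence of the boundary map, which fails for some doubly parabolic inner functions \cite[Ex.~1.3]{BFJK19}. We prove instead that, if some boundary point is missed, then the hyperbolic derivatives of the iterates cannot tend to zero.

\vspace{0.2cm}
{\bf Structure of the paper.} Section~\ref{sect-prelim} contains background material. In Section~\ref{sect-lifts} we prove the length--area estimate and define the limit set of backward orbits. Theorem~B is proved in Section~\ref{sect-B}, and Theorem~A in Section~\ref{sect-A}.

\vspace{0.2cm}
{\bf Notation.} We write $\bd U$ for the boundary of $U$ in $\Chat$, and $\partial U$ for its part in the domain of $f$. The Euclidean length of a path $\gamma$ is $|\gamma|$, area measure is $dA$, and $\lambda$ is normalized Lebesgue measure on $\partial\D$. Paths are piecewise $C^1$ and defined on compact intervals. Hyperbolic metrics have curvature $-1$. The chordal distance is
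\[
\sigma(z,z')=\frac{|z-z'|}{\sqrt{(1+|z|^2)(1+|z'|^2)}}\leq 1 .
\]
The letters $c$ and $C$ denote positive constants which may change from line to line.

\section{Preliminaries}\label{sect-prelim}

\subsection{Iteration in class $\K$}

For $f\in\K$, let $E(f)$ be the compact countable set of its singularities, so that $\Chat\sm E(f)$ is the largest set on which $f$ is meromorphic. Constant and M\"obius maps are excluded.

\begin{thm}{\bf (Fatou and Julia sets, {\normalfont\cite[Thms.~A and C]{BDH01}})}\label{thm-K}
Let $f\in\K$.
\begin{enumerate}[label={\em(\alph*)}]
\item For every $k\geq1$, $f^k\in\K$ and $\Fat(f^k)=\Fat(f)$.
\item The set $\Jul(f)$ is perfect and contains $E(f)$. If $z\notin E(f)$, then $z\in\Fat(f)$ if and only if $f(z)\in\Fat(f)$.
\item An invariant Fatou component is an attracting basin, a parabolic basin, a Baker domain or a rotation domain. In the first three cases, the iterates converge locally uniformly in it to a constant.
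\end{enumerate}
\end{thm}

By (a), it suffices to prove Theorems~A and~B for invariant components. Rotation domains occur in neither theorem. Hence, for the rest of the paper, {\em $U$ is an invariant Fatou component of $f\in\K$, and $f^n\to\zeta$ locally uniformly in $U$}. The point $\zeta$ lies in $U$ if $U$ is an attracting basin, and in $\bd U$ otherwise. After a M\"obius conjugation we assume $\infty\in\Jul(f)$, so that $U\subset\C$.

An isolated point of $\bd U$ would be isolated in $\Jul(f)$. Therefore $\bd U$ is perfect, and every non-empty relatively open subset of it is uncountable.

\subsection{The associated inner function}

Let $\pi\colon\D\to U$ be a universal covering, and let $g\colon\D\to\D$ be a lift of $f$, so that $\pi\circ g=f\circ\pi$. We write $\|Df^n(z)\|$ and $\|Dg^n(z)\|$ for the norms of the derivatives in the hyperbolic metrics of $U$ and $\D$. They are at most $1$, and $\|Dg^n(z)\|=\|Df^n(\pi(z))\|$.

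A Baker domain is {\em doubly parabolic} if it has a lift $g$ of doubly parabolic type in Cowen's classification \cite{Cow81,BFJK15}. This means that there are a domain $V\subset\D$ with $g(V)\subset V$, which every orbit enters, and a univalent map $\psi\colon V\to\C$ with $\psi\circ g=\psi+1$, such that every compact set $K\subset\C$ satisfies $K+n\subset\psi(V)$ for all large $n$.

\begin{lemma}{\bf (Hyperbolic contraction)}\label{lemma-contraction}
If $U$ is an attracting basin, a parabolic basin or a doubly parabolic Baker domain, then
\begin{equation}\label{eq-contraction}
\|Df^n(z)\|\to0\quad\text{as }n\to\infty,\text{ for every }z\in U.
\end{equation}
\end{lemma}
\begin{proof}
This is clear for attracting basins. In the doubly parabolic case, let $z\in V$ and $R>0$. For large $n$, the map $\psi^{-1}$ sends $D(\psi(z)+n,R)$ into $\D$, and $g^n=\psi^{-1}(\psi+n)$ near $z$. The Schwarz--Pick lemma gives $\|Dg^n(z)\|\leq C(z)/R$. Since every orbit enters $V$, \eqref{eq-contraction} follows. For a parabolic basin, argue in the same way with a Fatou coordinate on an attracting petal.
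\end{proof}

A holomorphic map $h\colon\D\to\D$ is {\em inner} if its radial limits $h^*(\xi)$ have modulus $1$ for $\lambda$-almost every $\xi$. The next lemma is known (see \cite{FJ25}); we include a short proof.

\begin{lemma}{\bf (Lifts are inner)}\label{lemma-inner}
The map $g^k$ is inner for every $k\geq1$.
\end{lemma}
\begin{proof}
Since $g^k$ is a lift of $f^k\in\K$, we may take $k=1$. Suppose that $g^*(\xi)\in\D$, and put $a=\pi(g^*(\xi))\in U$. The cluster set of $\pi(r\xi)$ as $r\to1$ is connected and lies in the countable set $f^{-1}(a)\cup E(f)$, so it is a single point $e$. As $\pi$ is a covering, $e\notin U$. Hence $e\in\Jul(f)$, and so $e\in E(f)$. By the Lehto--Virtanen theorem, $\pi$ has angular limit $e$ at $\xi$. By Privalov's uniqueness theorem, for each of the countably many $e\in E(f)$ this happens only on a null set of points $\xi$. See \cite[Sects.~4.1 and 6.1]{Pom92} for these two theorems.
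\end{proof}

We denote the Green function and the Poisson kernel of $\D$ by
\[
G(z,w)=\log\left|\frac{1-\overline wz}{z-w}\right|,\qquad P(z,\xi)=\frac{1-|z|^2}{|\xi-z|^2},
\]
and we write $G\mu(z)=\int G(z,w)\,d\mu(w)$. For an inner function $h$, the Julia--Carath\'eodory theorem shows that $|h'(\xi)|\coloneqq\lim_{r\to1}(1-|h(r\xi)|)/(1-r)$ exists in $(0,\infty]$.

\begin{thm}{\bf (Frostman)}\label{thm-frostman}
Let $h$ be a non-constant inner function. For every $w\in\D$ outside a set of zero area,
\begin{align}
\sum_{h(y)=w}G(z,y)&=G(h(z),w)&&\text{for all }z\in\D,\label{eq-green}\\
\sum_{h(y)=w}P(y,\xi)&=|h'(\xi)|\,P(w,h^*(\xi))&&\text{for $\lambda$-almost every }\xi.\label{eq-poisson}
\end{align}
\end{thm}

Indeed, $B=(h-w)/(1-\overline wh)$ is a Blaschke product for almost every $w$ \cite[Thm.~II.6.4]{Gar07}, which is \eqref{eq-green}. Identity \eqref{eq-poisson} is then the formula $|B'(\xi)|=\sum_{B(y)=0}P(y,\xi)$ of \cite[Thm.~2]{AC74}, combined with the chain rule.

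\subsection{Forbidden words}

We write $|v|$ for the length of a finite word $v$. The following is a case of a criterion of Miller \cite{Mil12}. The counting proof is also known; compare \cite{Pav22}.

\begin{lemma}{\bf (Avoiding forbidden words)}\label{lemma-miller}
Let $\mathcal B$ be a set of non-empty words in an alphabet with $d$ letters, such that
\[
\sum_{v\in\mathcal B}4^{-|v|}\leq\frac d4-1 .
\]
Then there is an infinite sequence of letters with no subword in $\mathcal B$.
\end{lemma}
\begin{proof}
Let $a_k$ be the number of words of length $k$ with no subword in $\mathcal B$, so that $a_0=1$. We prove by induction that $a_{k+1}\geq4a_k$. If we append a letter to one of these $a_k$ words, a subword in $\mathcal B$ can only appear at the end. The induction hypothesis gives $a_{k+1-j}\leq4^{1-j}a_k$ for $1\leq j\leq k+1$. Hence
\[
a_{k+1}\geq da_k-\sum_{v\in\mathcal B,\ |v|\leq k+1}a_{k+1-|v|}\geq a_k\Big(d-4\sum_{v\in\mathcal B}4^{-|v|}\Big)\geq4a_k .
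\]
Thus $a_k>0$ for all $k$, and compactness yields the sequence.
\end{proof}

\section{Lifts of paths and the backward limit set}\label{sect-lifts}

\subsection{A metric of finite area}

Fix a countable set $Z=\{a_1,a_2,\dots\}\subset\Chat$ which contains $E(f)$, the critical points of $f$, $\infty$ and $\zeta$, and which is completely invariant: for $z\notin E(f)$, we have $z\in Z$ if and only if $f(z)\in Z$. Such a set exists because the fibres of $f$ are countable, and it can be chosen to contain any prescribed point. Near each point of $\C\sm Z$, every iterate of $f$ is holomorphic with non-zero derivative. Define
\[
\rho(z)=\frac1{1+|z|^2}\Bigg(1+\sum_{j}\frac{2^{-j}}{\sigma(z,a_j)\log\big(e/\sigma(z,a_j)\big)}\Bigg),\qquad \ell(\gamma)=\int_\gamma\rho\,|dz| .
\]
The chordal diameter of a path $\gamma$ is at most $\ell(\gamma)$.

\begin{lemma}{\bf (The set $Z$ is infinitely far away)}\label{lemma-metric}
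We have $\int_\C\rho^2\,dA<\infty$. Moreover, let $z\in\C\sm Z$ and $R>0$. Then all paths $\gamma\subset\C\sm Z$ which start at $z$ and satisfy $\ell(\gamma)\leq R$ lie in one compact subset of $\C\sm Z$.
\end{lemma}
\begin{proof}
A chordal disk of radius $t$ has area $\pi t^2$ with respect to $dA/(1+|z|^2)^2$, and $\int_0^1 t^{-1}\log^{-2}(e/t)\,dt=1$. So the $j$-th term of $\rho$ has $L^2$-norm $2^{-j}\sqrt{2\pi}$, and $\rho\in L^2$. Along $\gamma$, the function $\log\log(e/\sigma(\cdot,a_j))$ changes by at most $2^j\ell(\gamma)$. Hence the paths in question stay at a definite distance from each $a_j$, and the closure of their union in $\Chat$ misses $Z$.
\end{proof}

\subsection{Admissible paths}

For $w\in U\sm Z$, let
\[
\Orb(w)=\{y\in U\colon f^n(y)=w\text{ for some }n\geq0\}.
\]
Since $w\neq\zeta$, the point $w$ is not periodic. So each $y\in\Orb(w)$ determines its exponent, which we denote by $n(y)$. Put
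\[
\Phi(w)=\sum_{y\in\Orb(w)}\frac{\rho(y)^2}{|(f^{n(y)})'(y)|^2}.
\]
Directly from the definition,
\begin{equation}\label{eq-Phi}
\rho(y)^2\leq\Phi(y)\leq|f'(y)|^2\,\Phi(f(y))\qquad\text{for }y\in U\sm Z.
\end{equation}

\begin{lemma}{\bf (Area estimate)}\label{lemma-area}
The function $\Phi$ is locally integrable in $U\sm\{\zeta\}$.
\end{lemma}
\begin{proof}
Let $K\subset U\sm\{\zeta\}$ be compact. There is $N$ such that $f^n(K)\cap K=\emptyset$ for $n\geq N$, so no orbit visits $K$ more than $N$ times. By a change of variables,
\[
\int_K\Phi\,dA=\sum_{n\geq0}\int_{U\cap f^{-n}(K)}\rho^2\,dA\leq N\int_\C\rho^2\,dA<\infty.\qedhere
\]
\end{proof}

\begin{defi}{\bf (Admissible paths and good points)}
A path $\gamma\subset U\sm Z$ is {\em admissible} if $\int_\gamma\Phi\,|dz|<\infty$. A point $w\in U\sm Z$ is {\em good} if $z\mapsto\Phi(z)/|z-w|$ is integrable in a neighbourhood of $w$.
\end{defi}

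\begin{lemma}{\bf (Existence of admissible paths)}\label{lemma-good}
\leavevmode
\begin{enumerate}[label={\em(\alph*)}]
\item Almost every point of $U$ is good. If $w$ is good, so is every point of $\Orb(w)$.
\item Any two good points of a domain $U'\subset U$ are joined by an admissible path in $U'$.
\item If $\pi\colon\D\to U$ is any universal covering, then the image under $\pi$ of the segment $[w,w']$ is admissible for almost every $(w,w')\in\D\times\D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first statement follows from Lemma~\ref{lemma-area} and Fubini's theorem. The second follows from \eqref{eq-Phi}, since $f$ is conformal near each point of $U\sm Z$.

(b) Let $D$ be a disk compactly contained in $U'\sm\{\zeta\}$, and let $w\in D$ be good. Using polar coordinates at $w$ and the countability of $Z$, we see that $[w,z]$ is admissible for almost every $z\in D$. So two good points of $D$ are joined by an admissible path made of two segments. For the general case, use a chain of such disks and pick good points in the overlaps.

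(c) The function $(\Phi\circ\pi)|\pi'|$ is locally integrable outside the discrete set $\pi^{-1}(\zeta)$, and almost every segment misses the countable set $\pi^{-1}(Z)$. Apply Fubini's theorem on an exhaustion of $\D\sm\pi^{-1}(\zeta)$ by compact sets.
\end{proof}

\begin{prop}{\bf (Lifts are square-summable)}\label{prop-lifts}
Let $\gamma$ be an admissible path from $w$ to $w'$. For each $y\in\Orb(w)$ there is a unique path $\gamma[y]\subset U$ starting at $y$ such that $f^{n(y)}\circ\gamma[y]=\gamma$, and this path is admissible. Sending $y$ to the endpoint of $\gamma[y]$ defines a bijection from $\Orb(w)$ to $\Orb(w')$. Moreover,
\begin{equation}\label{eq-l2}
\sum_{y\in\Orb(w)}\ell(\gamma[y])^2\leq|\gamma|\int_\gamma\Phi\,|dz|<\infty .
\end{equation}
\end{prop}
\begin{proof}
Parametrize $\gamma$ by arc length, and let $n=n(y)$. Any partial lift avoids $Z$, so it can be continued locally in a unique way. Suppose that the lift is defined on $[0,t_0)$. Its $\ell$-length is at most $\int_\gamma\sqrt\Phi\,|dz|<\infty$. By Lemma~\ref{lemma-metric}, it converges to a point $y_0\in\C\sm Z$ as $t\to t_0$. Then $f^n$ is conformal near $y_0$ and $f^n(y_0)=\gamma(t_0)$. Hence $y_0\in\Fat(f)\cap\overline U=U$, and the lift extends. So the whole of $\gamma$ lifts, and the lift is admissible by \eqref{eq-Phi}. Lifting the reversed path gives the inverse of the endpoint map.

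By the Cauchy--Schwarz inequality,
\[
\ell(\gamma[y])^2\leq|\gamma|\int_0^{|\gamma|}\frac{\rho(\gamma[y](t))^2}{|(f^{n(y)})'(\gamma[y](t))|^2}\,dt .
\]
For fixed $t$, the points $\gamma[y](t)$ are distinct elements of $\Orb(\gamma(t))$. Summing over $y$ gives \eqref{eq-l2}.
\end{proof}

\subsection{The backward limit set}

\begin{lemma}{\bf (Independence of the base point)}\label{lemma-limit}
The set of accumulation points of $\Orb(w)$ in $\Chat$ is the same for all good points $w$. It is a closed subset of $\bd U$, and it contains $\Per(U)$.
\end{lemma}
\begin{proof}
Join two good points $w,w'$ by an admissible path. Proposition~\ref{prop-lifts} gives a bijection $y\mapsto y'$ from $\Orb(w)$ to $\Orb(w')$ with $\sum\sigma(y,y')^2<\infty$. So the two sets have the same accumulation points. If $K\subset U$ is compact, then $w\notin f^n(K)$ for large $n$, so $K\cap\Orb(w)$ is finite. Thus all accumulation points lie in $\bd U$.

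Let $p\in\Per(U)$, with $\Gamma$ and $k$ as in the definition. Let $H$ be the branch of $f^{-k}$ fixing $p$, defined on a neighbourhood $D$ of $p$ such that $H(D)\subset D$ and $H^j\to p$ on $D$. For some $t_0$, we have $\Gamma(t)\in D$ and $\Gamma(t+1)=H(\Gamma(t))$ whenever $t\geq t_0$. Let $V\subset U\cap D$ be a disk around $\Gamma(t_0)$. Each $H^j(V)$ is a connected subset of $\Fat(f)$ which meets $\Gamma$, so it lies in $U$. If $w\in V$ is good, the points $H^j(w)\in\Orb(w)$ converge to $p$.
\end{proof}

From now on $\Lambda(U)$ denotes this set of accumulation points, which we call the {\em backward limit set} of $U$. It does not depend on the choice of $Z$, since almost every point is good for two given choices. To prove Theorem~B, we must show that it is non-empty and perfect, and that $\Per(U)$ is dense in it.

\section{Coding trees and periodic points. Proof of Theorem B}\label{sect-B}

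\subsection{Links and trees}

Fix a good point $w$ and write $\Orb=\Orb(w)$. A {\em link} is an admissible path $\gamma$ from $w$ to a point $y_\gamma\in\Orb$, and its {\em order} is $n(y_\gamma)$. By Lemma~\ref{lemma-good}, every point of $\Orb$ is the endpoint of a link.

For $y\in\Orb$, let $y*\gamma$ be the endpoint of $\gamma[y]$. By Proposition~\ref{prop-lifts}, the map $y\mapsto y*\gamma$ is an injection of $\Orb$ into itself, and
\[
f^{n(y)}(y*\gamma)=y_\gamma,\qquad n(y*\gamma)=n(y)+n(y_\gamma).
\]
The {\em product} $\gamma\delta$ of two links is the link obtained by following $\gamma$ and then $\delta[y_\gamma]$. By uniqueness of lifts, $(\gamma\delta)[y]$ is $\gamma[y]$ followed by $\delta[y*\gamma]$. In particular, $y*(\gamma\delta)=(y*\gamma)*\delta$.

Let $\beta_1,\dots,\beta_d$ be links of the same order $N\geq1$ with distinct endpoints. They generate a {\em coding tree}. For a word $v=v_1\dots v_k$ in $\{1,\dots,d\}$, define the {\em vertex} and the {\em edge}
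\[
z_v=w*(\beta_{v_1}\cdots\beta_{v_k}),\qquad e_v=\beta_{v_k}[z_{v_1\dots v_{k-1}}],
\]
where $z_\emptyset=w$. Thus $e_v$ runs from $z_{v_1\dots v_{k-1}}$ to $z_v$. Uniqueness of lifts gives
\begin{equation}\label{eq-shift}
f^N\circ e_{v_1v_2\dots v_k}=e_{v_2\dots v_k}\qquad\text{for }k\geq2 .
\end{equation}

Distinct words have distinct vertices. Indeed, $n(z_v)=Nk$ determines $k$, and $f^{N(k-1)}(z_v)=z_{v_k}$ determines $v_k$. Injectivity of $y\mapsto y*\beta_{v_k}$ then determines $z_{v_1\dots v_{k-1}}$, and we continue by induction.

Let $S$ be the shift on $\{1,\dots,d\}^{\mathbb N}$, and let $\omega|k$ be the word formed by the first $k$ letters of a sequence $\omega$. The {\em branch} of $\omega$ is the concatenation of the edges $e_{\omega|1},e_{\omega|2},\dots$

\begin{prop}{\bf (Closing a recurrent branch)}\label{prop-closing}
Let $\Sigma\subset\{1,\dots,d\}^{\mathbb N}$ be closed and non-empty, with $S(\Sigma)\subset\Sigma$. Assume that
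\[
\ell(e_{\omega|k})\leq C\,2^{-k}\qquad\text{for all }\omega\in\Sigma\text{ and }k\geq1 .
\]
Then the branch of each $\omega\in\Sigma$ lands at a point $x(\omega)\in\C\sm Z$. If $\omega$ is recurrent under $S$, then $x(\omega)$ lies in the closure of $\Per(U)$.
\end{prop}

\begin{proof}
Write $F=f^N$.
\begin{enumerate}
\item {\em The branches stay in a compact set.}

The branches of sequences in $\Sigma$ have uniformly bounded $\ell$-length. By Lemma~\ref{lemma-metric}, they lie in a compact set $Y\subset\C\sm Z$. Since $\rho$ is bounded below on $Y$, we have $|e_{\omega|k}|\leq C2^{-k}$. So each branch lands at a point $x(\omega)\in Y$, and $e_{\omega|k}$ lies within distance $C2^{-k}$ of $x(\omega)$. The map $\omega\mapsto x(\omega)$ is continuous, and $F(x(\omega))=x(S\omega)$ by \eqref{eq-shift}. Hence $X=\{x(\omega)\colon\omega\in\Sigma\}$ is compact and $F(X)\subset X$.

\item {\em The map $F$ is expanding on $X$.}

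Near $Y$, the map $F$ is holomorphic and $F'\neq0$. So $\log|F'|$ is Lipschitz on $Y$. Let $\omega\in\Sigma$ and $k\geq1$. The iterate $F^k$ maps $e_{\omega|k+1}$ onto one of the paths $\beta_i$, each of which has positive length. Therefore $|(F^k)'(z)|\geq c\,2^k$ at some point $z\in e_{\omega|k+1}$. For $0\leq j<k$, the point $F^j(z)$ lies on $e_{(S^j\omega)|k+1-j}$, so
\[
|F^j(z)-F^j(x(\omega))|\leq C\,2^{j-k}.
\]
These distances have a uniformly bounded sum. By the chain rule, $|(F^k)'(x(\omega))|\geq c\,2^k$, with $c$ independent of $\omega$ and $k$.

In particular, some iterate of $F$ has derivative of modulus at least $4$ on $X$. Its local inverses along $X$ are contractions on disks of a uniform radius. Composing them, we obtain $r>0$ and $\theta\in(0,1)$ with the following property. For all $x\in X$ and $k\geq1$ there is a branch $H$ of $F^{-k}$ on $D(F^k(x),r)$ such that
\begin{equation}\label{eq-branch}
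H(F^k(x))=x,\qquad |H'|\leq C\theta^k .
\end{equation}

\item {\em Construction of the periodic point.}

Choose $m$ such that, for every $\omega'\in\Sigma$, the branch of $\omega'$ lies in $D(x(\omega'),r/4)$ from the vertex $z_{\omega'|m}$ onwards. Let $\omega\in\Sigma$ be recurrent. There are arbitrarily large $k$ with $(S^k\omega)|m=\omega|m$. Take one with $C\theta^k<1/4$, and put
\[
z=z_{\omega|m},\qquad x=x(\omega),\qquad x'=x(S^k\omega)=F^k(x),\qquad D=D(x',r).
\]
Both $x$ and $x'$ are within $r/4$ of $z$, so $|x-x'|<r/2$. The branch $H$ in \eqref{eq-branch} therefore maps $D$ into $D(x',3r/4)$. Being a contraction, it has a fixed point $p$, which attracts all of $D$ and satisfies $|p-x|\leq C\theta^kr$. This is a repelling periodic point of $f$.

\item {\em Construction of the periodic access.}

The part of the branch of $S^k\omega$ beyond $z$, with its endpoint $x'$ included, is a curve in $D$. It has two lifts under $F^k$ which end at $x$: its image under $H$, and the part of the branch of $\omega$ beyond $z_{\omega|m+k}$. Since $F^k$ is locally injective at every point of the latter, the two lifts coincide. Hence $H(z)=z_{\omega|m+k}$.

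Let $\delta$ be the part of the branch of $\omega$ between $z$ and $H(z)$. It lies in $U\cap D(x,r/4)\subset U\cap D$. The paths $\delta,H(\delta),H^2(\delta),\dots$ form a curve $\Gamma$ which lands at $p$ and satisfies $F^k(\Gamma(t+1))=\Gamma(t)$. Each of these paths is mapped onto $\delta$ by an iterate of $f$, so $\Gamma\subset\Fat(f)$. As $\Gamma$ is connected, $\Gamma\subset U$. Thus $p\in\Per(U)$. Finally, $p\to x(\omega)$ as $k\to\infty$.\qedhere
\end{enumerate}
\end{proof}

\subsection{A tree near a given preimage}

Assume now that $f|_U$ is not injective. The points with at least two preimages in $U$ form a non-empty open set, so we can choose the good point $w$ among them. Fix links $\alpha_1,\alpha_2$ of order $1$ with distinct endpoints. The tree which they generate has infinitely many vertices, so $\Orb$ is infinite.

\begin{prop}{\bf (Periodic points near preimages)}\label{prop-near}
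Let $\varepsilon>0$. For all but finitely many $y\in\Orb$, there is a point $x\in\overline{\Per(U)}\sm Z$ with $\sigma(x,y)\leq2\varepsilon$.
\end{prop}

\begin{proof}
For a word $u=u_1\dots u_j$ in $\{1,2\}$, write $\alpha_u=\alpha_{u_1}\cdots\alpha_{u_j}$, with $y*\alpha_\emptyset=y$. For fixed $y\in\Orb$ the points $y*\alpha_u$ are distinct, because $f^{n(y)}$ maps them to distinct vertices of the tree generated by $\alpha_1,\alpha_2$. Put
\[
Q(y)=\ell(\alpha_1[y])^2+\ell(\alpha_2[y])^2 .
\]
By \eqref{eq-l2}, $\sum_{y\in\Orb}Q(y)<\infty$. We shall use the estimate
\begin{equation}\label{eq-binary}
\sum_{|u|=L}\ell(\alpha_u[y])^2\leq2^L\sum_{|u|<L}Q(y*\alpha_u)\qquad(y\in\Orb,\ L\geq1).
\end{equation}
To see it, let $\ell_1,\dots,\ell_L$ be the lengths of the $L$ lifts which make up $\alpha_u[y]$. Then $(\sum_j\ell_j)^2\leq\sum_j2^j\ell_j^2$ by the Cauchy--Schwarz inequality, and the $j$-th lift is shared by the $2^{L-j}$ words with the same first $j$ letters.

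\begin{enumerate}
\item {\em Choice of $y$.}

Take a finite set $A\subset\Orb$ with $\sum_{y'\notin A}Q(y')\leq\varepsilon^2/2$. An equality $y*\alpha_u=a\in A$ forces $|u|\leq n(a)$, and the pair $(u,a)$ determines $y$. Hence all but finitely many $y\in\Orb$ satisfy
\begin{equation}\label{eq-y}
\sum_uQ(y*\alpha_u)\leq\frac{\varepsilon^2}2,
\end{equation}
where the sum is over all finite words. Fix such a point $y$, and a link $\beta$ ending at $y$.

\item {\em The tree.}

Let $L$ be a large integer. The $d=2^L$ links
\[
\beta_u=\beta\alpha_u,\qquad u\in\{1,2\}^L,
\]
have order $N=n(y)+L$ and distinct endpoints $y*\alpha_u$. We regard each $u\in\{1,2\}^L$ as one letter, and let $z_v$, $e_v$ be the vertices and edges of the tree generated by these links.

\begin{claim*}
We have $\sum_{|v|\geq2}\ell(e_v)^2\leq2d\,t_L$, where $t_L\to0$ as $L\to\infty$.
\end{claim*}

Let $v$ be a non-empty word and $u$ a letter. The edge $e_{vu}$ consists of $\beta[z_v]$ followed by $\alpha_u[z_v*\beta]$. By \eqref{eq-binary},
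\[
\sum_u\ell(e_{vu})^2\leq2d\Big(\ell(\beta[z_v])^2+\sum_{|u'|<L}Q\big(z_v*(\beta\alpha_{u'})\big)\Big),
\]
where $u'$ runs over words in $\{1,2\}$. The points $z_v$ are distinct. The points $z_v*(\beta\alpha_{u'})$ are also distinct for distinct pairs $(v,u')$. Indeed, the exponent $N|v|+n(y)+|u'|$ determines $|v|$, because $|u'|<N$. The image under $f^{N|v|}$ is $y*\alpha_{u'}$, which determines $u'$, and injectivity then determines $z_v$. All these points have exponent at least $L$. Summing over $v$, we obtain the claimed bound with
\[
t_L=\sum_{y'\in\Orb,\ n(y')\geq L}\big(\ell(\beta[y'])^2+Q(y')\big).
\]
The link $\beta$ does not depend on $L$, so $t_L\to0$ by \eqref{eq-l2}.

\item {\em The subshift.}

Let $\mathcal B$ consist of the letters $u$ with $\ell(\alpha_u[y])>\varepsilon$, together with the words $v$ such that $|v|\geq2$ and $\ell(e_v)>\varepsilon2^{-|v|}$. By \eqref{eq-binary} and \eqref{eq-y}, at most $d/2$ letters belong to $\mathcal B$. A longer word $v\in\mathcal B$ satisfies $4^{-|v|}<\varepsilon^{-2}\ell(e_v)^2$. Hence, if $L$ is large enough,
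\[
\sum_{v\in\mathcal B}4^{-|v|}\leq\frac d8+\frac{2d\,t_L}{\varepsilon^2}\leq\frac d4-1 .
\]
By Lemma~\ref{lemma-miller}, the set $\Sigma$ of sequences with no subword in $\mathcal B$ is non-empty. It is closed and shift-invariant, and it satisfies the hypothesis of Proposition~\ref{prop-closing}.

By Birkhoff's recurrence theorem, $\Sigma$ contains a recurrent sequence $\omega$. Then $x(\omega)\in\overline{\Per(U)}\sm Z$. Since the first letter of $\omega$ is not in $\mathcal B$,
\[
\sigma(y,x(\omega))\leq\sigma(y,z_{\omega|1})+\sum_{k\geq2}\ell(e_{\omega|k})\leq\varepsilon+\frac\varepsilon2 .\qedhere
\]
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem B]
The backward limit set $\Lambda(U)$ is non-empty because $\Orb$ is infinite, and it contains $\overline{\Per(U)}$ by Lemma~\ref{lemma-limit}. Let $x\in\Lambda(U)$. Since $\Lambda(U)$ does not depend on $Z$, we may assume that $x\in Z$. Every neighbourhood of $x$ contains infinitely many points of $\Orb$. By Proposition~\ref{prop-near}, it also contains a point of $\overline{\Per(U)}\sm Z$. Therefore $x\in\overline{\Per(U)}$, and $x$ is not isolated in $\Lambda(U)$.
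\end{proof}

\section{Backward orbits reach the whole boundary. Proof of Theorem A}\label{sect-A}

Theorem~A follows from Theorem~B and the next result, in which $f|_U$ is not assumed to be non-injective.

\begin{thm}{\bf (The backward limit set of a contracting component)}\label{thm-whole}
Suppose that $U$ satisfies \eqref{eq-contraction}. Then $\Lambda(U)=\bd U$.
\end{thm}

\begin{proof}[Proof of Theorem A]
By Lemma~\ref{lemma-contraction} and Theorem~\ref{thm-whole}, $\Lambda(U)=\bd U$. In view of Theorem~B, it only remains to check that $f|_U$ is not injective.

Suppose it is. Let $w$ be good. The set $\Orb(w)$ is infinite, so it is a sequence $w=y_0,y_1,\dots$ with $f(y_{n+1})=y_n$. If $\alpha$ is a link ending at $y_1$, then $\alpha[y_n]$ joins $y_n$ to $y_{n+1}$. Hence $\sigma(y_n,y_{n+1})\to0$, by \eqref{eq-l2}. It follows that every point of $\Lambda(U)\sm E(f)$ is fixed by $f$. So $\Lambda(U)$ is countable, whereas $\bd U$ is not.
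\end{proof}

\subsection{Proof of Theorem \ref{thm-whole}}

Suppose that $\Lambda(U)\neq\bd U$. Since $\Lambda(U)$ is closed and $\bd U$ is perfect, there is a finite point $x\in\bd U\sm\Lambda(U)$. For each good $w$, the set $\Orb(w)$ misses some disk $D(x,1/j)$. Hence there are a disk $W=D(x,2r)$ and a compact set $K\subset U$ of positive area, consisting of good points, such that
\begin{equation}\label{eq-omit}
f^n(U\cap W)\cap K=\emptyset\qquad\text{for all }n\geq0 .
\end{equation}
We shall push a cut-off function supported in $W$ forward by the iterates of $g$. This produces positive harmonic functions whose growth along an orbit is incompatible with \eqref{eq-contraction}.

\begin{enumerate}
\item {\em Every smooth Jordan curve in $U\cap W$ has its interior in $U$.}

Suppose that the interior $\Omega\subset W$ of such a curve $\gamma$ is not contained in $U$. Then $\Omega$ meets $\bd U$. By \eqref{eq-contraction} and dominated convergence, the hyperbolic length of $f^n(\gamma)$ tends to $0$. For the same reason, if $z\in\gamma$, then $\dist_U(f^n(z),f^{n+1}(z))\to0$.

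The injectivity radius of $U$ at $f^n(z)$ does not tend to $0$ (compare \cite{BFJK15}). This is clear if $\zeta\in U$. If $\zeta\in\bd U$ and the radius tended to $0$, the orbit would eventually stay in a single component of the thin part of $U$ \cite[Chap.~D]{BP92}. Since the orbit leaves every compact set, this component would be a cusp. But $\bd U$ has no isolated points.

Consequently, for some large $n$, the curve $f^n(\gamma)$ lies in a small embedded closed hyperbolic disk $\Delta\subset U$ centred at $f^n(z)$. Since $\zeta\notin K$, we may assume that $\Delta\cap K=\emptyset$. Take $e\in(\Omega\cap\bd U)\sm Z$. Then $f^n(e)\in\Jul(f)$, so $f^n$ maps the points of $U\cap\Omega$ close to $e$ into the domain $U\sm\Delta$. Choose one of them, $y$, such that $f^n(y)$ is good. By Lemma~\ref{lemma-good}, an admissible path in $U\sm\Delta$ joins $f^n(y)$ to a point of $K$. Its lift starting at $y$ cannot meet $\gamma$, so it ends in $U\cap\Omega$. This contradicts \eqref{eq-omit}.

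\item {\em A cut-off function and a harmonic function on $\D$.}

Let $W'=D(x,r)$. Let $V'$ be a component of $U\cap W'$, and let $V$ be the component of $U\cap W$ containing it. By Step~1, both are simply connected. So $\pi$ maps a component $\widetilde V$ of $\pi^{-1}(V)$ conformally onto $V$.

Take a smooth function $b\colon\C\to[0,1]$, compactly supported in $W$ and equal to $1$ on $W'$. Define $\chi=b\circ\pi$ on $\widetilde V$, and $\chi=0$ on $\D\sm\widetilde V$. Since $\pi(\partial\widetilde V\cap\D)\subset\partial W$, the function $\chi$ is smooth on $\D$. By conformal invariance,
\[
\int_\D|\nabla\chi|^2\,dA<\infty,\qquad\text{and}\qquad\nu\coloneqq\frac1{2\pi}\Delta(\chi^2)\,dA\ \text{ has finite total variation.}
\]
Put $\mu=|\nu|$ and $M=\chi^2+G\nu$. Then $M$ is harmonic, and
\begin{equation}\label{eq-M}
|M-\chi^2|\leq G\mu .
\end{equation}
The mean of $G\mu$ over the circle $|z|=t$ is at most $\mu(\D)\log(1/t)$, which tends to $0$ as $t\to1$. Since $0\leq\chi^2\leq1$, the Poisson formula on these circles gives $0\leq M\leq1$. It also shows that $M(0)$ is the limit of the means of $\chi^2$.

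\begin{claim*}
$M(0)>0$.
\end{claim*}

The connected set $\Chat\sm V'$ contains $x$ and $\Chat\sm W'$. So $W'\sm V'$ contains a non-degenerate continuum. Its equilibrium Green potential in $W'$ is a function $u\colon W'\to(0,1]$ which is harmonic on $V'$ and tends to $0$ at $\partial W'$. The function equal to $u\circ\pi$ on $\widetilde V\cap\pi^{-1}(V')$, and to $0$ elsewhere, is subharmonic on $\D$. It lies between $0$ and $\chi^2$, and it is not identically zero. Its means over the circles $|z|=t$ increase to a positive limit, which proves the claim.

Thus $M$ is the Poisson integral of a function $m\colon\partial\D\to[0,1]$ which is positive on a set of positive measure.

\item {\em Pushing forward.}

For $k\geq0$ and $w\in\D$, let $\mu_k=(g^k)_*\mu$, and define
\[
M_k(w)=\int_{\partial\D}m(\xi)\,|(g^k)'(\xi)|\,P\big(w,(g^k)^*(\xi)\big)\,d\lambda(\xi),\qquad s_k(w)=\Big(\sum_{g^k(y)=w}\chi(y)^2\Big)^{1/2},
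\]
with the convention $0\cdot\infty=0$. Each $M_k$ is either a positive harmonic function or identically $\infty$. By Lemma~\ref{lemma-inner} and \eqref{eq-poisson}, $M_k(w)=\sum_{g^k(y)=w}M(y)$ for almost every $w$. As $g$ maps null sets to null sets, it follows that
\begin{equation}\label{eq-recursion}
M_{k+1}(w)=\sum_{g(y)=w}M_k(y)\qquad\text{for almost every }w.
\end{equation}
By \eqref{eq-green}, $\sum_{g^k(y)=w}G\mu(y)=G\mu_k(w)$ for almost every $w$. So \eqref{eq-M} gives
\begin{equation}\label{eq-compare}
M_k\leq s_k^2+G\mu_k,\qquad s_k^2\leq M_k+G\mu_k\qquad\text{almost everywhere.}
\end{equation}

For every finite positive measure $\mu'$ on $\D$, we have $\int_\D G\mu'\,dA\leq C\mu'(\D)$. By \eqref{eq-omit}, $s_k=0$ on $\pi^{-1}(K)$. Hence the integrals of $M_k$ over $\pi^{-1}(K)$ are bounded independently of $k$. This set has positive area, so Harnack's inequality shows that the $M_k$ are harmonic and that
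\[
T(z)\coloneqq\sup_kM_k(z)\in(0,\infty)\qquad\text{for every }z\in\D .
\]

\item {\em The functions $\sqrt{M_k}$ are uniformly Lipschitz in the hyperbolic metric.}

In this step the constants do not depend on $k$ or $z$. Let $z\in\D$, and let $\tau$ be an automorphism of $\D$ with $\tau(0)=z$. Put $h=\tau^{-1}\circ g^k$ and $B=D(0,1/2)$, and define
\[
\kappa(w)=\Big(\sum_{h(y)=w}\frac{|\nabla\chi(y)|^2}{|h'(y)|^2}\Big)^{1/2},\qquad\text{so that}\qquad\int_\D\kappa^2\,dA=\int_\D|\nabla\chi|^2\,dA .
\]
By Lemma~\ref{lemma-good}(c), the image of $[w,w']$ under $\pi\circ\tau$ is admissible for almost every $(w,w')\in B\times B$. For such a pair and any $y\in h^{-1}(w)$, lift this image by $f^k$ starting at $\pi(y)$, using Proposition~\ref{prop-lifts}, and then by $\pi$ starting at $y$. The result is a lift of $[w,w']$ under $h$ which avoids the critical points of $h$. The same applies to the reversed segment, so these lifts identify the fibres of $h$ over all points of $[w,w']$. Minkowski's inequality now gives, for almost every pair,
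\[
|s_k(\tau(w))-s_k(\tau(w'))|\leq\int_{[w,w']}\kappa\,|dz| .
\]
The integral of the right-hand side over $B\times B$ is at most $C\int_B\kappa\,dA\leq C$.

By \eqref{eq-compare}, $|\sqrt{M_k}-s_k|\leq\sqrt{G\mu_k}$ almost everywhere. Moreover, $(G\mu_k)\circ\tau$ is the Green potential of a measure of mass $\mu(\D)$. Therefore
\[
\int_B\int_B\Big|\sqrt{M_k(\tau(w))}-\sqrt{M_k(\tau(w'))}\Big|\,dA(w)\,dA(w')\leq C .
\]
Harnack's inequality gives $M_k\circ\tau\leq3M_k(z)$ on $B$. Together with the mean value property, this yields
\[
\int_B|M_k\circ\tau-M_k(z)|\,dA\leq C\sqrt{M_k(z)} .
\]
By the gradient estimate for harmonic functions, $|\nabla(M_k\circ\tau)(0)|\leq C\sqrt{M_k(z)}$. Hence there is $L>0$ such that every $\sqrt{M_k}$, and so also $\sqrt T$, is $L$-Lipschitz with respect to $\dist_\D$.

\item {\em Growth of $T$ along an orbit.}

Choose an orbit $z_n=g^n(z_0)$ which contains no critical point of $g$, and such that \eqref{eq-green} for $g$ and \eqref{eq-recursion} for all $k$ hold at each $w=z_{n+1}$. Almost every $z_0$ has these properties. Put
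\[
Y_n=g^{-1}(z_{n+1})\sm\{z_n\},\qquad\eta_n=\sum_{y\in Y_n}G(z_n,y),\qquad T_n=T(z_n).
\]
Subtracting $G(z,z_n)$ from both sides of \eqref{eq-green} and letting $z\to z_n$, we find that $\eta_n=-\log\|Dg(z_n)\|$. By \eqref{eq-contraction} and the chain rule,
\begin{equation}\label{eq-diverge}
\sum_n\eta_n=\infty .
\end{equation}

\begin{claim*}
For every $n\geq0$,
\begin{equation}\label{eq-growth}
T_{n+1}\geq T_n\Big(1+\frac1{12}\min\big\{1,\ \eta_n\,e^{\sqrt{T_n}/(2L)}\big\}\Big).
\end{equation}
\end{claim*}

Fix $k$, and put $A=M_k(z_n)$ and $R=\sqrt A/(2L)$. By Step~4, $M_k\geq A/4$ on the closed hyperbolic disk of radius $R$ about $z_n$. If $t=\dist_\D(z_n,y)\geq R$, Harnack's inequality then gives $M_k(y)\geq\frac A4e^{R-t}$.

If some $y\in Y_n$ has $t\leq R+1$, then $M_k(y)\geq A/(4e)\geq A/12$. Otherwise every $y\in Y_n$ has $t>R+1$, so $G(z_n,y)=\log\coth(t/2)\leq3e^{-t}$, and
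\[
M_k(y)\geq\frac A{12}\,e^R\,G(z_n,y).
\]
In both cases \eqref{eq-recursion} gives
\[
M_{k+1}(z_{n+1})=A+\sum_{y\in Y_n}M_k(y)\geq A\Big(1+\frac1{12}\min\{1,\eta_ne^R\}\Big).
\]
The right-hand side is a continuous increasing function of $A$. Taking the supremum over $k$ proves the claim.

\item {\em Conclusion.}

By \eqref{eq-diverge} and \eqref{eq-growth}, $T_n$ increases to $\infty$. On the other hand, Step~4 and the Schwarz--Pick lemma give
\[
\sqrt{T_{n+1}}\leq\sqrt{T_n}+L\dist_\D(z_0,z_1).
\]
So $T_{n+1}/T_n\to1$. For large $n$, the minimum in \eqref{eq-growth} is therefore not $1$, and
\[
T_{n+1}-T_n\geq\frac1{12}\,\eta_nT_n\,e^{\sqrt{T_n}/(2L)}\geq\eta_nT_nT_{n+1}.
\]
That is, $\eta_n\leq1/T_n-1/T_{n+1}$ for all large $n$. Hence $\sum_n\eta_n<\infty$, contradicting \eqref{eq-diverge}.
\end{enumerate}
Theorem~\ref{thm-whole}, and with it Theorem~A, is proved.\qed

\end{document}
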